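\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\surf}{\operatorname{surf}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\WS}{\mathrm{WS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{The optimal surface ratio of space-filling curves and foams\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Space-filling curves are used to divide a domain into parts of equal volume with small boundaries. How small can these boundaries be, and how much is lost when all partitions must come from a single curve? We answer both questions asymptotically in the dimension~$d$. In the best partitions into many equal volumes, the parts have on average $\sqrt2+o(1)$ times the surface area of a ball of the same volume. This determines the high-dimensional asymptotics of Kelvin's foam problem. For the worst section of the best space-filling curve, the factor is $2\sqrt2+o(1)$. Thus, in the limit, using a curve costs exactly a factor two. Every generalized Hilbert curve loses a factor of order at least~$\sqrt d$.
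\end{abstract}

\section{Introduction}

A space-filling curve runs through all points of a $d$-dimensional region and thereby puts them in a linear order. The first examples, by Peano, Hilbert and Lebesgue, traverse a square by recursive subdivision~\cite{Sagan}. Today such curves are a standard tool for load balancing. To distribute a domain over $N$ processors, one cuts the curve into $N$ sections of equal volume. The same curve serves for every $N$, and work can be moved between processors by moving the cuts. The price is paid in communication, which is modelled by the surface area of the sections.

For this reason, Haverkort's inventory of three-dimensional Hilbert curves~\cite{inventory} includes the worst-case \emph{surface ratio} $\WS$ among its quality measures. The inventory identifies the best self-similar Hilbert curves under this measure, improves on them with curves that use several rules, and leaves the entry for a general lower bound empty. Behind that entry lie two questions. The first is how little surface any partition into equal volumes can have. This is Kelvin's problem~\cite{Kelvin}. The second is how much more surface is needed if partitions of all sizes must be cut from one curve.

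In this paper we settle both questions for $d\to\infty$. We obtain the following results.
\begin{itemize}
\item The least possible average surface area of the parts, in a partition into many equal volumes, is $\sqrt2+o(1)$ times that of a ball of the same volume. The best bounds known to us were $1$ and $2$.
\item There are cube-filling curves of which \emph{every} section has at most $2\sqrt2+o(1)$ times the surface area of a ball of the same volume, not counting the outside of the cube. No curve does better, even if we only measure the average over the $N$ equal sections, for each $N$.
\item The infimum of $\WS$, over all curves that fill any region, is $(2+o(1))\sqrt{\pi e/d}$. Every generalized Hilbert curve has $\WS\geq1$.
\end{itemize}
The lower bounds assume no recursive structure. The curves that attain them are of the type of Lebesgue's curve: they are continuous, but they bridge jumps in the scanning order by line segments. All results are asymptotic, and they give no new numbers for $d=3$.

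We begin with the definitions, the precise statements and the earlier work. Next we generate partitions with little surface and turn them into curves. We then derive the lower bounds from one inequality for nested partitions. The two main technical lemmas are proved in the appendices.

\section{Defining curves by subdivision trees}\label{sec:defining}

In this paper, a \emph{curve} is a continuous map $\gamma:[0,1]\to\R^d$ whose image has positive volume, such that intervals with disjoint interiors have images that intersect in volume zero. The curve \emph{fills} its image. A \emph{section} is the image of a closed interval. The volume of a section depends continuously and additively on the interval, so any curve can be cut into $N$ consecutive sections of equal volume.

Let $Q=[0,1]^d$, where $d\geq3$. A \emph{polyhedron} is a finite union of $d$-dimensional convex polytopes. It need not be connected. When we intersect or subtract polyhedra, we take the closure of the interior of the result. The parts of a \emph{partition} may overlap in volume zero.

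A \emph{subdivision tree} is an infinite ordered tree of polyhedra with root $Q$, in which each node is partitioned by its children (finitely many, and at least two), and the largest diameter at depth $j$ tends to zero as $j\to\infty$. Such a tree defines a curve by Lebesgue's method~\cite{Sagan}. Give the root the interval $[0,1]$. If a node has $n$ children, divide its interval into $2n-1$ equal closed intervals and give the odd-numbered ones to the children. A parameter value that lies in the intervals of an infinite chain of nodes is mapped to the common point of these nodes. On the remaining gaps we interpolate linearly.

The interval of a node is mapped to the union of that node and countably many line segments in its convex hull. Hence the map is continuous, and it is a curve that fills~$Q$.

\section{Quality measures of partitions and curves}\label{sec:measures}

We write $\area$ for $(d-1)$-dimensional Hausdorff measure. For $A\subseteq Q$, let $\surf(A)$ be the area of the part of $\partial A$ that lies in the interior of $Q$. We normalize as follows:
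\[
\kappa=2\sqrt{\pi e d},\qquad \rho(A)=\frac{\surf(A)}{\kappa\,\vol(A)^{1-1/d}}.
\]
A ball of unit volume has surface area $(1+o(1))\sqrt{2\pi ed}$. So a ball inside $Q$ has $\rho=1/\sqrt2+o(1)$. Throughout, $o(1)$ refers to $d\to\infty$.

\begin{theorem}\label{th:partitions}
For each $\eps>0$ and all sufficiently large $d$:
\begin{itemize}
\item[(a)] for every $N$, there is a partition of $Q$ into $N$ polyhedra of equal volume whose average $\rho$-value is at most $1+\eps$;
\item[(b)] for $N\geq d^d$, every partition of $Q$ into $N$ measurable sets of equal volume has average $\rho$-value at least $1-\eps$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{th:curves}
For each $\eps>0$ and all sufficiently large $d$:
\begin{itemize}
\item[(a)] there is a curve that fills $Q$, such that every section $S$ has $\surf(S)\leq(2+\eps)\kappa\vol(S)^{1-1/d}$;
\item[(b)] for every curve that fills $Q$, there are infinitely many $N$ such that its $N$ consecutive sections of equal volume have average $\rho$-value at least $2-\eps$.
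\end{itemize}
\end{theorem}

The surface ratio $\WS$ of~\cite{inventory} counts the complete boundary of a section. It is the supremum of $(\area(\partial S)/2d)^{d/(d-1)}/\vol(S)$ over all sections $S$ of positive volume. Any curve that has a cube as a section has $\WS\geq1$.

\begin{corollary}\label{cor:WS}
The infimum of $\WS$ over all curves in $\R^d$ is $(2+o(1))\sqrt{\pi e/d}$.
\end{corollary}

\section{Previous results on the surface of sections and foams}

Zumbusch~\cite{Zumbusch} showed that the partitions induced by standard curves are optimal up to a factor that depends on the dimension. Hungersh\"ofer and Wierum~\cite{HW} analysed the constants for planar curves, and Gadouleau and Weinzierl~\cite{GW} studied adaptive grids. In three dimensions, Haverkort~\cite{inventory} found that the best self-similar Hilbert curves have $\WS=1.74$, and he reached $1.70$ with two rules. Curves that subdivide cubes into cubes cannot be near-optimal in high dimensions, since a cube in the interior of $Q$ has $\rho=\sqrt{d/\pi e}$. We know of no earlier curves with $\rho=o(\sqrt d)$ for all sections.

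Kelvin's problem was solved in the plane by Hales~\cite{Hales}. In three dimensions the best known foam is that of Weaire and Phelan~\cite{WP}. In general, the isoperimetric inequality shows that a cell has at least the surface area of a ball of the same volume. Twice that amount is achievable. By the Minkowski--Hlawka theorem there is a lattice whose Voronoi cell contains a ball of half the radius, and a convex body with inradius $r$ has surface area at most $d/r$ times its volume. Kindler et al.~\cite{KORW}, and then Alon and Klartag~\cite{AK}, obtained the order $\sqrt d$ even for tiles that are translated by $\mathbb Z^d$. For Gaussian measure, Milman and Neeman~\cite{MN} found the exact minimizers among partitions into at most $d+1$ parts. Their theorem is the closest relative of Theorem~\ref{th:partitions}(b), and it suggests the factor $\sqrt2$. We do not use it, as we need an inequality for nested partitions.

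Our construction combines Ruelle's Poisson cascades~\cite{Ruelle}, the Poisson functional representation of Li and El Gamal~\cite{LEG}, and the successive refinement of Gaussian sources~\cite{EC}. With a single level it is the Gaussian Voronoi tessellation studied by Gusakova et al.~\cite{GKT}. Our lower bound uses vector fields in the manner of the paired calibrations of Lawlor and Morgan~\cite{LM}, together with a heat-flow monotonicity that goes back to Bakry and Ledoux~\cite{BL}.

\section{Generating partitions with little surface}\label{sec:generating}

A \emph{wall system} $W$ is a finite union of $(d-1)$-dimensional convex polytopes. Its \emph{rooms} in a polyhedron $A$ are the components of $\operatorname{int}(A)\setminus W$. For a polyhedron $B$ with Lebesgue density $\theta_B(x)$ at $x$, we put
\[
W(B)=2\int_W\theta_B\;d\area .
\]
Thus a wall is counted once for each side on which $B$ touches it. The function $W(\cdot)$ is additive, and $\area(W\cap\partial B)\leq W(B)$.

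\begin{lemma}\label{lem:walls}
Fix $\eps\in(0,\frac12]$ and $L\geq1$, and let $d$ be sufficiently large. For any polyhedron $A\subseteq Q$ and any widths $s_m=s_1(1+\eps)^{1-m}>0$, there are random wall systems $W_1\subseteq\dots\subseteq W_L$ in $A$ such that for each $m$:
\begin{itemize}
\item[(i)] any hyperplane intersects any room of $W_m$ in an area of at most $2\,((1+2\eps)s_m)^{d-1}$;
\item[(ii)] $\Ex\,W_m(A)\leq(2+3\eps)\,\kappa\vol(A)/s_m$.
\end{itemize}
If $L=1$, the factor $2+3\eps$ can be replaced by $1+\eps$.
\end{lemma}

The proof is in Appendix~\ref{apx:walls}. The walls come from a random tree of centres. Each leaf has a score at each point, and the point is assigned to the leaf with the highest score and to that leaf's ancestors. Coarse walls therefore depend on the finer levels as well.

To obtain parts of prescribed volume, we \emph{sweep} a polyhedron room by room: we list the rooms, and move a hyperplane through each of them in turn. Stopping the sweep at any moment creates a single cut inside a single room.

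\begin{proof}[Proof of Theorem~\ref{th:partitions}(a)]
Apply Lemma~\ref{lem:walls} with $A=Q$, $L=1$ and $s_1=N^{-1/d}/((1+\eps)(1+2\eps))$. Choose an outcome for which $W_1(Q)$ is at most its mean. Sweep $Q$ and cut it into $N$ equal volumes. The sum of the surfaces is at most
\[
(1+\eps)^2(1+2\eps)\,\kappa N^{1/d}+4N^{1/d}(1+\eps)^{1-d}.
\]
So the average $\rho$-value is at most $1+O(\eps)+o(1)$.
\end{proof}

\section{From partitions to curves}\label{sec:curves}

Lemma~\ref{lem:walls} controls averages over a bounded range of scales. For a curve we must control every section at every scale. We do this in three steps.

\paragraph{Sharing the walls evenly}
We need a bound on the cost of straight cuts.

\begin{lemma}\label{lem:cuts}
A hyperplane orthogonal to a coordinate axis cuts the interior of a polyhedron $A\subseteq Q$ in an area of at most $\vol(A)+\surf(A)$. For at least one axis, all such cuts have area at most $\vol(A)+\surf(A)/\sqrt d$.
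\end{lemma}
\begin{proof}
As a function of $x_i\in(0,1)$, the area of the cross-section has mean $\vol(A)$. By the divergence theorem, its essential variation is at most $\int|n_i|$, where $n$ is the unit normal and the integral is over the part of $\partial A$ in the interior of $Q$. Finally, $\sum_i|n_i|\leq\sqrt d$.
\end{proof}

Cutting $A$ into \emph{slabs} will always mean cutting orthogonally to an axis as in the second statement. A \emph{halving tree} of $A$ is a complete binary tree of polyhedra $A_w$, indexed by binary words $w$, in which the root is $A$ and each internal node is partitioned into two children of equal volume.

We use the necklace theorem~\cite{HR,AW}: given $k$ finite non-atomic measures on an interval, there are at most $k$ cuts such that the resulting subintervals can be divided into two classes that each receive half of every measure.

\begin{lemma}\label{lem:halving}
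Fix $\eps>0$ and $T>0$, and let $d$ be sufficiently large. For any polyhedron $A\subseteq Q$ and any half-space $H$, there is a halving tree of $A$ of depth $\lfloor Td\rfloor$ in which all nodes satisfy
\[
\vol(A_w\cap H)=2^{-|w|}\vol(A\cap H)\quad\text{and}\quad
\rho(A_w)\leq 2\cdot2^{-|w|/d}\rho(A)+2+\eps .
\]
\end{lemma}
\begin{proof}
It suffices to prove this for small $\eps$, with $2+O(\eps)$ in place of $2+\eps$. Let $a_j=(2^{-j}\vol(A))^{1/d}$, so that the nodes at depth $j$ must have volume $a_j^d$. Put $s_1=a_0/((1+\eps)(1+2\eps))$. Let $m(j)$ be the smallest $m\geq1$ with $(1+\eps)^{1-m}\leq2^{-j/d}$. Then
\[
(1+2\eps)s_{m(j)}\leq a_j/(1+\eps)\quad\text{and}\quad a_j/s_{m(j)}\leq1+O(\eps).
\]
For $j\leq Td$ we have $m(j)\leq L$, where $L$ depends only on $\eps$ and $T$.

We first find walls that are good on all $L$ levels at once. Cut $A$ into $n$ slabs of equal volume, where $n>L^3/\eps^4$ is a constant, and apply Lemma~\ref{lem:walls} to each slab independently. In each slab, condition on the event that none of the $L$ values in (ii) exceeds $L/\eps$ times the stated bound on its mean. By Markov's inequality this event has probability at least $1-\eps$, so the conditioning raises the means by a factor of at most $1/(1-\eps)$. By Chebyshev's inequality, there is now an outcome in which, on each level, the sum over the slabs is at most $1/(1-\eps)+\eps$ times the sum of the bounds. Take the union of these walls and the cuts between the slabs. By Lemma~\ref{lem:cuts}, we obtain $W_1\subseteq\dots\subseteq W_L$ that satisfy (i) and
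\begin{equation}\label{eq:Wm}
W_m(A)\leq(2+O(\eps))\,\kappa\vol(A)/s_m+2n\bigl(\vol(A)+\surf(A)/\sqrt d\bigr).
\end{equation}

Now consider a node $A_w$ at depth $j$. Let $X_w$ be the part of $\partial A_w$ that lies in the interior of $Q$ and outside $W_{m(j)}$; its closure is a wall system. Sweep $A_w$ through the rooms of $W_{m(j)}$, with a hyperplane that is not parallel to any wall of $W_L$ or $X_w$. The $k=L+3$ additive functions
\[
\vol(\cdot),\quad\vol(\,\cdot\cap H),\quad X_w(\cdot),\quad W_1(\cdot),\ \dots,\ W_L(\cdot)
\]
grow continuously during the sweep. The necklace theorem gives two children that share all of them evenly, using at most $k$ cuts. Each cut has area at most $2(a_j/(1+\eps))^{d-1}$. Since $X_w(A_w)=\area(X_w)$, each child $w'$ has
\[
\area(X_{w'})\leq\tfrac12\area(X_w)+2k\,(1+\eps)^{1-d}a_j^{d-1}.
\]
For $i<j$ we have $2^{-(j-i)}a_i^{d-1}\leq a_j^{d-1}$. It follows that, at depth $j$,
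\[
\area(X_w)\leq2^{-j}\surf(A)+4kTd\,(1+\eps)^{1-d}a_j^{d-1}.
\]
Furthermore, $\surf(A_w)\leq W_{m(j)}(A_w)+\area(X_w)$ and $W_{m(j)}(A_w)=2^{-j}W_{m(j)}(A)$. Using \eqref{eq:Wm} and $a_j\leq1$, we get
\[
\surf(A_w)\leq(1+o(1))\,2^{-j}\surf(A)+(2+O(\eps)+o(1))\,\kappa a_j^{d-1}.
\]
Dividing by $\kappa a_j^{d-1}$ completes the proof.
\end{proof}

\paragraph{Staggering the restarts}
If we apply Lemma~\ref{lem:halving} again to a leaf, then $\rho$ rises for a while, because the old boundary is added to the new walls. We hide this rise by letting only a small fraction of each node restart at any one depth. At the same time, we force the diameters to shrink.

\begin{lemma}\label{lem:tree}
Fix $\eps\in(0,\frac12]$ and let $K=\lceil1/\eps\rceil$. For sufficiently large $d$, there is a subdivision tree in which every node has $\rho\leq2+33\eps$, and every child has between $1/(2K)$ and $1/2$ of the volume of its parent.
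\end{lemma}
\begin{proof}
Call a partition of a polyhedron \emph{fair} if each part has between $1/(2K)$ and $1/K$ of the volume. If $A$ is partitioned into sets $A_i$ with volume fractions $f_i\geq1/(2K)$, then
\begin{equation}\label{eq:union}
\rho(A)\leq\sum_if_i^{1-1/d}\rho(A_i)\leq(2K)^{1/d}\sum_if_i\,\rho(A_i).
\end{equation}

\emph{Splitting.} Let $H$ be a half-space whose boundary is orthogonal to an axis. For a polyhedron $U$, let $\alpha(U)\in[0,\frac12]$ be the smaller of the volume fractions of $U$ on the two sides of $\partial H$. We make a fair partition $U_1,U_2,\dots$ of $U$ as follows. First cut $U$ along $\partial H$.
\begin{itemize}
\item If $\alpha(U)=0$ or $\alpha(U)\geq1/(2K)$, cut each non-empty side, of volume fraction $f$, into $\lceil Kf\rceil$ slabs of equal volume.
\item Otherwise, cut the larger side into $K$ slabs with volume fractions $1/K-\alpha(U),1/K,\dots,1/K$, and join the smaller side to the first slab.
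\end{itemize}
In both cases each $\alpha(U_l)$ is $0$ or $K\alpha(U)$. By Lemma~\ref{lem:cuts}, for large $d$ we have $\sum_l\surf(U_l)\leq4\surf(U)+\kappa\vol(U)^{1-1/d}$. So if $\rho(U)\leq3$, then
\begin{equation}\label{eq:split}
\sum_l\surf(U_l)\leq13\,\kappa\vol(U)^{1-1/d}\quad\text{and}\quad\rho(U_l)\leq26K.
\end{equation}

\emph{Bundles.} Let $\Delta=\lceil d\log_2(52K/\eps)\rceil$. We use Lemma~\ref{lem:halving} with a constant $T$ such that $Td\geq4K\Delta$. A \emph{bundle} is a polyhedron $P$ with a fair partition into \emph{strands} $P_1,\dots,P_n$, where $P_i$ comes with a halving tree of depth $i\Delta$ whose nodes all have $\rho\leq2+2\eps$. Note that $n\leq2K$. The cube $Q$ is a bundle: cut it into $K$ equal axis-parallel boxes along one axis, each with $\rho=o(1)$, and apply Lemma~\ref{lem:halving} to each.

\emph{One round.} Given a bundle $P$ and a half-space $H$, we extend the tree of each strand $P_i$ to depth $D=(2K+1)\Delta$. Split each leaf $U$ of that tree as above, and apply Lemma~\ref{lem:halving} to each part $U_l$. The descendant of $U$ with relative address $v$ is defined as $\bigcup_l(U_l)_v$. By \eqref{eq:split}, its $\rho$-value is at most $26+(2+\eps)(2K)^{1/d}\leq30$. If $|v|\geq\Delta$, then each $(U_l)_v$ has $\rho\leq2+2\eps$ by the choice of $\Delta$, so that the union has $\rho\leq(2K)^{1/d}(2+2\eps)$. Hence the nodes of strand $i$ can exceed this last bound only at depths strictly between $i\Delta$ and $(i+1)\Delta$.

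For $|w|\leq D$, put $P_w=\bigcup_i(P_i)_w$. These sets form a halving tree of $P$. At each depth at most one strand is exceptional, so by \eqref{eq:union},
\[
\rho(P_w)\leq(2K)^{1/d}\bigl((2K)^{1/d}(2+2\eps)+30/K\bigr)\leq2+33\eps .
\]
For $|w|=D$, we give $P_w$ the children $(P_1)_w,\dots,(P_n)_w$. Each of these has the form $\bigcup_l(U_l)_v$ with $|v|=D-i\Delta\geq\Delta$. It is therefore a bundle: its strands are the sets $(U_l)_v$, with their subtrees of depth $l\Delta$. These subtrees exist because $|v|+l\Delta\leq4K\Delta$. We apply the next round to all of the new bundles.

\emph{Diameters.} Use the same $H$ in consecutive rounds, and consider the finitely many leaves of the trees of all current strands. The halving trees of the sets $U_l$ preserve $\alpha$. So each round multiplies the smallest positive $\alpha$-value of these leaves by at least $K$, as long as there is one. After finitely many rounds, all leaves have $\alpha=0$. One round later, every bundle lies in such a leaf, and hence on one side of $\partial H$. Then we move on to the next half-space, in an enumeration of all half-spaces $\{x_i\leq h\}$ with $h$ rational. Thus the largest diameter tends to zero.
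\end{proof}

\paragraph{Arbitrary sections}
It remains to pass from nodes to sections.

\begin{proof}[Proof of Theorem~\ref{th:curves}(a)]
Take the curve defined by the tree of Lemma~\ref{lem:tree}, and let $S=\gamma([s,t])$ have volume $v$. Consider the maximal nodes whose intervals lie in $[s,t]$, and let $v_1,v_2,\dots$ be their volumes. The set $S$ consists of these nodes, countably many segments, and at most two more points. As $d\geq3$, the segments have area zero. So $v=\sum v_i$ and
\[
\surf(S)\leq(2+33\eps)\,\kappa\sum_iv_i^{1-1/d}.
\]
If $v=0$ we are done. Otherwise, the terms with $v_i\geq v/d$ add up to at most $d^{1/d}v^{1-1/d}$. Any other maximal node has a parent of volume less than $2Kv/d$ whose interval contains $s$ or $t$. These parents lie on two paths in the tree, along which the volumes at least halve in each step. Each parent has at most $2K$ children. So the other terms add up to at most $16K(2Kv/d)^{1-1/d}=o(1)\,v^{1-1/d}$. Since $\eps$ was arbitrary, the claim follows.
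\end{proof}

\section{Lower bounds}\label{sec:lower}

We write $\Per(E)$ for the perimeter of $E$ in $\R^d$ in the sense of De Giorgi~\cite{AFP}, which is at most $\area(\partial E)$. Both lower bounds follow from the next lemma, which is proved in Appendix~\ref{apx:lower}.

\begin{lemma}\label{lem:nested}
Fix numbers $0=J_0<J_1<\dots<J_L$, a constant $C$, and a non-increasing function $f:[0,\infty)\to[0,1]$ that vanishes beyond $J_L$. Put $q_m=(\int_{J_m}^\infty f^2)^{1/2}$.

Let $\Omega\subset\R^d$ be a bounded set of positive volume. Let $\mathcal P_1,\dots,\mathcal P_L$ be finite partitions of $\Omega$, each refining the previous one, such that the cells of $\mathcal P_m$ have volume at most $(2\pi e/J_m)^{d/2}$. Put
\[
S_0=\frac{\Per(\Omega)}{\vol(\Omega)},\qquad S_m=\frac1{\vol(\Omega)}\sum_{E\in\mathcal P_m}\Per(E).
\]
If $S_0\leq1$ and $S_L\leq C\sqrt d$, then
\[
\sum_{m=1}^L(q_{m-1}-q_m)\,S_m\;\geq\;\sqrt{2d}\,\Bigl(\int_0^\infty f-o(1)\Bigr),
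\]
where $o(1)$ is uniform over all $\Omega$ and all such partitions.
\end{lemma}

Note that $\kappa/\sqrt{2\pi e/J}=\sqrt{2dJ}$. Also, in a partition of $Q$, the perimeters add up to at most $\Per(Q)$ plus the sum of the values $\surf(E)$.

\begin{proof}[Proof of Theorem~\ref{th:partitions}(b)]
We may assume that the average $\rho$-value $\bar\rho$ is at most $1$. Scale the cube so that the parts have volume $(2\pi e)^{d/2}$. Then $S_0\leq1$, because $N\geq d^d$, and $S_1\leq1+\bar\rho\sqrt{2d}$. Lemma~\ref{lem:nested}, with $L=1$, $J_1=1$ and $f=1$ on $[0,1]$, gives $S_1\geq(1-o(1))\sqrt{2d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:curves}(b)]
Fix $\lambda>1$ and $L$. Let $J_m=\lambda^{m-1}$ for $m\geq1$, and let $f(x)=1/\max(x,1)$ on $[0,J_L]$. Then $q_0\leq\sqrt2$, $q_m\leq J_m^{-1/2}$ for $m\geq1$, $q_L=0$, and $\int f=1+(L-1)\ln\lambda$.

Take any $N_1\geq d^d$ and let $N_m=N_1\lceil\lambda^{d/2}\rceil^{m-1}$. Let $\mathcal P_m$ consist of the $N_m$ consecutive sections of equal volume. Suppose that each $\mathcal P_m$ has average $\rho$-value at most $c$, where $c\leq2$. After scaling as in the previous proof, Lemma~\ref{lem:nested} applies, and $S_m\leq(c+o(1))\sqrt{2dJ_m}$. Summation by parts gives
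\[
\sum_{m=1}^L(q_{m-1}-q_m)\sqrt{J_m}=\sum_{m=0}^{L-1}q_m\bigl(\sqrt{J_{m+1}}-\sqrt{J_m}\bigr)\leq\sqrt2+(L-1)(\sqrt\lambda-1).
\]
Hence
\[
c\geq\frac{1+(L-1)\ln\lambda}{\sqrt2+(L-1)(\sqrt\lambda-1)}-o(1).
\]
The fraction exceeds $2-\eps/2$ if we choose $\lambda$ close to $1$ and then $L$ large. So for large $d$, one of $N_1,\dots,N_L$ has the required property, and $N_1$ can be arbitrarily large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:WS}]
Let $\Omega$ be the region filled by a curve with finite $\WS$. Then $\Omega$ has finite perimeter, so the previous proof applies, with complete boundaries, once $N_1$ is large enough to make $S_0\leq1$. For the upper bound, restrict the curve of Theorem~\ref{th:curves}(a) to the interval of a small node that contains the centre of $Q$. Finally, $(2\kappa/2d)^{d/(d-1)}=(2+o(1))\sqrt{\pi e/d}$.
\end{proof}

The same arguments apply to Kelvin's problem in its usual form, for periodic partitions of $\R^d$ into bounded cells of equal volume, not necessarily connected. For the lower bound, let $\Omega$ be the union of the cells in a large block of periods, so that $S_0\to0$. For the upper bound, tile space with translates of the partition of Theorem~\ref{th:partitions}(a), with $N$ so large that the faces of the cubes are negligible.

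\section{Conclusions}

\begin{table}[ht]
\centering
\def\arraystretch{1.25}
\begin{tabular}{|l|c|c|}
\hline
 & $\rho$ & surface relative to a ball\\
\hline
a single ball & $1/\sqrt2$ & $1$\\
best partition into many equal volumes & $1$ & $\sqrt2$\\
worst section of the best curve & $2$ & $2\sqrt2$\\
worst section of a generalized Hilbert curve & $\geq\sqrt{d/\pi e}$ & $\geq\sqrt{2d/\pi e}$\\
\hline
\end{tabular}
\caption{Surface areas in $d$ dimensions, up to factors $1+o(1)$.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} summarizes the results. In high dimensions, having to fill space costs a factor $\sqrt2$ in surface area, and having to do so along one curve costs a further factor $2$. The lower bound shows where this second factor comes from: it only uses that the partitions at different scales are nested.

Our curves are not vertex-continuous in the sense of~\cite{inventory}, and their locality measures $\mathrm{WL}_p$ are infinite. We do not know whether the constant $2$ can be attained by curves with finite $\mathrm{WL}_p$. We have also made no attempt to estimate the dimension from which they outperform Hilbert curves.

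\appendix

\section{The area of the walls}\label{apx:walls}

\begin{proof}[Proof of Lemma~\ref{lem:walls}]
Put $J_0=0$ and $J_m=2\pi e/s_m^2$, so that $\kappa/s_m=\sqrt{2dJ_m}$. Let $\varphi_m$ be the centred Gaussian density on $\R^d$ with variance $1/J_m$ per coordinate, and let $\varphi_0\equiv1$.

\emph{The tree of centres.} The nodes of level $1$ are the points $(y,\Gamma)$ of a Poisson process on $\R^d\times(0,\infty)$ with Lebesgue intensity. A node of level $m-1$ with centre $y'$ has as its children the points $(y,\Gamma)$ of an independent Poisson process. Its intensity is the Gaussian law with mean $y'$ and variance $1/J_{m-1}-1/J_m$, times Lebesgue measure. The leaves are the nodes of level $L$. A leaf with ancestral line $(y_1,\Gamma_1),\dots,(y_L,\Gamma_L)$ has the following \emph{score} at $x\in\R^d$:
\[
T(x)=-\sum_{m=1}^L\frac{\ln\Gamma'_m}{J_m},\qquad\text{where}\quad\Gamma'_m=\Gamma_m\,\frac{\varphi_{m-1}(x-y_{m-1})}{\varphi_m(x-y_m)}.
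\]
With $z_0=0$ and $z_m=J_m(y_m-x)$, we have $\nabla T(x)=\sum_m(z_m-z_{m-1})/J_m$.

\emph{The law at a fixed point.} Given $y_{m-1}$, the ratio $\varphi_m(x-y_m)/\varphi_{m-1}(x-y_{m-1})$ is a probability density with respect to the law of $y_m$ (Lebesgue measure if $m=1$). By the mapping theorem, the values $\Gamma'_m$ of the children of a node form a Poisson process of unit rate, and their centres are independent marks drawn from this tilted law. Completing the square shows that, under the tilted law, $z_m-z_{m-1}$ is a centred Gaussian with variance $J_m-J_{m-1}$ per coordinate, whatever $y_{m-1}$ is. So, for fixed $x$, the increments $z_m-z_{m-1}$ of all nodes are independent of each other and of all scores. In particular, if the lines of two leaves first differ at level $j$, then, given the scores, the difference of their gradients is a centred Gaussian with variance $2w_j$ per coordinate, where
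\[
w_j=\sum_{m=j}^L\frac{J_m-J_{m-1}}{J_m^2}.
\]

Call a Poisson process on $\R$ \emph{of type $\beta$} if its intensity is $c\,e^{-\beta u}du$ with $0<c<\infty$. We use the following standard facts about such a process.
\begin{itemize}
\item It has finitely many points above any level, and the gap between its two highest points is exponential with rate $\beta$.
\item Its maximum has finite exponential moments of all orders in $(0,\beta)$. For $\beta'>\beta$, the sum of $e^{\beta'u}$ over its points is almost surely finite.
\item Shifting its points by independent copies of a variable $M$ with $\Ex\,e^{\beta M}<\infty$ preserves the type.
\end{itemize}
The values $-\ln(\Gamma'_m)/J_m$ of the children of a node are of type $J_m$, and $J_1<\dots<J_L$. By induction from the leaves, the best contribution of the levels below a node of level $j$ has a finite exponential moment of order $J_j$. By induction from the root, given the values $\Gamma'$ of the levels less than $j$, the partial scores of all nodes of level $j$ are of type $J_j$. Hence so are the best leaf scores of these nodes.

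Let $a(x)$ be the best leaf. Let $a_j(x)$ be the best leaf whose ancestor of level $j$ differs from that of $a(x)$, and let $G_j(x)$ be the difference of their scores. We have shown that $G_j(x)$ is exponential with rate $J_j$. With $G_0=\infty$ we have $G_0\geq G_1\geq\dots\geq G_L$, and thus
\begin{equation}\label{eq:gap}
\Pr[G_j(x)<\eta\leq G_{j-1}(x)]=e^{-J_{j-1}\eta}-e^{-J_j\eta}\leq(J_j-J_{j-1})\,\eta .
\end{equation}

\emph{The cells.} All scores are quadratic in $x$, with the same quadratic part. After removing that part they are affine, so their maxima on $Q$ are attained at vertices. At each vertex, only finitely many scores exceed any given level. Hence only finitely many leaves matter on $Q$, and the regions in which they are best are convex polytopes. Almost surely, no two leaves have the same gradient and no three have collinear gradients, because the centres $y_L$ have densities. So exactly two leaves tie at almost every point of a wall. A \emph{cell of level $m$} is the union of the regions of the leaves below a node of level $m$.

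Let $F_j$ be the area of the walls in the interior of $A$ between leaves whose lines first differ at level $j$. Consider such a wall, and let $u$ be the difference of the two gradients. Away from the edges of the wall, for small $\eta$, the event in \eqref{eq:gap} holds in a layer of width $2\eta/|u|$ around it. Therefore
\[
2F_j\leq\liminf_{\eta\to0}\frac1\eta\int_A\mathbf 1[G_j(x)<\eta\leq G_{j-1}(x)]\;\bigl|\nabla T_{a(x)}-\nabla T_{a_j(x)}\bigr|\,dx .
\]
On this event, the lines of $a(x)$ and $a_j(x)$ first differ at level $j$. By Fatou's lemma, \eqref{eq:gap} and independence,
\[
\Ex[2F_j]\leq\vol(A)\,(J_j-J_{j-1})\sqrt{2d\,w_j}.
\]
If $L=1$, this is $\vol(A)\sqrt{2dJ_1}$. In general, $w_1\leq2/J_1$, and $w_j\leq1/J_{j-1}$ for $j\geq2$. Since $\sqrt{J_j/J_{j-1}}=1+\eps$ for $j\geq2$, we get
\[
(J_j-J_{j-1})\sqrt{w_j}\leq(2+2\eps)\bigl(\sqrt{J_j}-\sqrt{J_{j-1}}\bigr)\qquad\text{for all }j\geq1.
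\]
So the walls between cells of level $m$ contribute at most $(2+2\eps)\sqrt{2dJ_m}\vol(A)$ to the mean of $W_m(A)$.

\emph{Trimming the cells.} For each $m$, take an independent, uniformly shifted grid of cubes of width $\eps/\sqrt{J_m}$. In a cell of level $m$ with centre $y_m$, add as walls the faces of those grid cubes that miss the open ball of radius $(1+\eps)\sqrt{d/J_m}$ around $y_m$. Let $W_m$ consist of the walls between cells of level $m$ and the added walls of the levels up to $m$, all restricted to $A$.

At a fixed point $x$, the vector $z_m$ of the best leaf is Gaussian with variance $J_m$ per coordinate. By Gaussian concentration, $x$ lies outside the ball with probability at most $e^{-\eps^2d/2}$. The grid has mean area $d\sqrt{J_m}/\eps$ per unit volume. So the added walls contribute $o(\sqrt{dJ_m})\vol(A)$ to the mean of $W_m(A)$, which proves (ii).

Each room of $W_m$ lies in a single grid cube, or in the union of the grid cubes that meet one of the balls. So it lies in a ball of radius $(1+2\eps)\sqrt{d/J_m}$. The unit ball of $\R^n$ has volume at most $(2\pi e/n)^{n/2}$. Taking $n=d-1$, and using $(d/(d-1))^{(d-1)/2}\leq\sqrt e<2$, we obtain (i).
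\end{proof}

\section{Proving the inequality for nested partitions}\label{apx:lower}

The idea is to examine the cells through a small Gaussian window, and to give each cell a vector that points from the centre of the window towards the cell. If neighbouring cells could have opposite vectors, the divergence theorem would only give the isoperimetric bound. We show that their vectors essentially cannot form an obtuse angle.

We keep the notation of Lemma~\ref{lem:nested} and discard cells of volume zero. We regard $\R^d$ as the only cell of level $0$. Constants in $O(\cdot)$ depend only on the data fixed in the lemma. Since the partitions are nested, $S_0\leq S_1\leq\dots\leq S_L$.

\paragraph{Gaussian windows}
For $\tau>0$, put $t=2\tau/d$. For $y\in\R^d$, write points as $x=y+\sqrt t\,g$, and let $\mu_y$ be the measure under which $g$ is a standard Gaussian. For a cell $E$, define the following functions of $y$:
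\[
p_E=\mu_y(E),\qquad\ell_E=-\ln p_E,\qquad b_E=\frac1{p_E}\int_Eg\,d\mu_y .
\]
The cell of level $0$ has $\ell=0$ and $b=0$.

Probabilities refer to the following experiment. We choose $x$ uniformly in $\Omega$ and an independent standard Gaussian $g$, and we put $y=x-\sqrt t\,g$. Equivalently, $(x,y)$ has law $\mathbf 1_\Omega(x)\,d\mu_y(x)\,dy/\vol(\Omega)$. Let $E_m$ be the cell of level $m$ that contains $x$, and abbreviate $\ell_{E_m}$ and $b_{E_m}$ to $\ell_m$ and $b_m$. Then $b_m=\Ex[g\mid y,E_m]$.

Let $I=\Phi'\circ\Phi^{-1}$, where $\Phi$ is the standard normal distribution function. Recall that $II''=-1$, and that $I(p)\sim p\sqrt{2\ln(1/p)}$ as $p\to0$. We use two classical inequalities.
\begin{itemize}
\item The Gaussian isoperimetric inequality~\cite{Borell,ST}: a set of standard Gaussian measure $p$ has Gaussian perimeter at least $I(p)$.
\item Riesz's rearrangement inequality~\cite[Theorem 3.7]{LL}: among sets $E$ and $B$ of given volumes, $\int_B\mu_y(E)\,dy$ is largest for concentric balls.
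\end{itemize}

\begin{lemma}\label{lem:typical}
We always have $|b_E|^2\leq2\ell_E$. Moreover, for each $\eta\in(0,1)$ there is a constant $M$ such that, for large $d$ and a suitable $\tau\in[d^{1/4},d^{1/2}]$, the following hold with probability at least $1-\eta$, simultaneously for all $1\leq j\leq k\leq L$:
\begin{align}
&(1-\eta)\tau J_k\leq\ell_k\leq M\tau,\label{eq:R1}\\
&|\ip{b_j}{b_k}-2\ell_j|\leq\eta\tau,\label{eq:R2}\\
&|\ip{g}{b_k}-2\ell_k|\leq\eta\tau.\label{eq:R3}
\end{align}
\end{lemma}
\begin{proof}
\emph{Step 1: the lower bound in \eqref{eq:R1}.} Let $E\in\mathcal P_k$, $h=(1-\eta)\tau J_k$ and $B=\{y:p_E>e^{-h}\}$. Since $\int p_E\,dy=\vol(E)$, we have $\vol(B)\leq e^h\vol(E)$. Let $R$ be the radius of a ball with the volume of $E$, so that $R^2\leq(1+o(1))\,d/J_k$. By Riesz's inequality, the probability that $y\in B$, given $x\in E$, is at most the probability that $|x^*-\sqrt t\,g|\leq Re^{h/d}$. Here $x^*$ is uniform in the centred ball of radius $R$. For $\tau\in[d^{1/4},d^{1/2}]$,
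\[
R^2e^{2h/d}\leq R^2+(2-2\eta+o(1))\,\tau .
\]
On the other hand, $R^2-|x^*|^2$ is non-negative with mean $O(1)$, the variable $\sqrt t\,\ip{x^*}{g}$ has mean zero and variance $O(\tau)$, and $t|g|^2/\tau\to2$ in probability. So $|x^*-\sqrt t\,g|^2=R^2+(2+o(1))\tau$ in probability. Hence $\ell_k\geq h$ with probability $1-o(1)$.

\emph{Step 2: the choice of $\tau$.} Put $r_m=I(p_{E_m})/p_{E_m}$. Among sets of given Gaussian measure, half-spaces have the largest barycentre, so $|b_m|\leq r_m$. Integrating the Gaussian isoperimetric inequality over $y$ gives
\[
\Ex\,r_m=\frac1{\vol(\Omega)}\sum_{E\in\mathcal P_m}\int I(p_E)\,dy\leq\sqrt t\,S_m=O(\sqrt\tau).
\]
We have $\partial_tp_E=\frac12\Delta_yp_E$ and $\nabla_yp_E=p_Eb_E/\sqrt t$. We may differentiate under the integral and integrate by parts, because $E$ is bounded and so $p_E$ has Gaussian decay. This gives $\partial_t\int I(p_E)\,dy=\frac12\int|\nabla p_E|^2/I(p_E)\,dy$, and therefore
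\[
\frac{\partial}{\partial\ln\tau}\,\frac{\Ex\,r_m}{\sqrt\tau}=-\frac1{2\sqrt\tau}\,\Ex\,\frac{r_m^2-|b_m|^2}{r_m}.
\]
The quantity $\sum_m\Ex\,r_m/\sqrt\tau$ is positive and bounded, while $\ln\tau$ ranges over an interval of length $\frac14\ln d$. So we can fix $\tau$ such that
\[
\sum_m\Ex\,\frac{r_m^2-|b_m|^2}{r_m}=O(\sqrt\tau/\ln d).
\]
By Markov's inequality there is a constant $M$ such that, with probability at least $1-\eta/2$, all $r_m^2$ are at most $M\tau$. On this event, $r_m^2-|b_m|^2=o(\tau)$ in probability. By Step 1, $\ell_m\to\infty$ in probability, so that $2\ell_m=(1+o(1))r_m^2$. Thus, outside an event of probability $\eta/2+o(1)$, we have \eqref{eq:R1} and $D_m:=\ell_m-|b_m|^2/2=o(\tau)$ for all $m$.

\emph{Step 3: concentration.} Let $\delta_j=\ell_j-\ip{g}{b_j}+|b_j|^2/2$. Given $y$ and $E_j$, the mean of $\delta_j$ is $D_j$, and the mean of $e^{-\delta_j}$ is
\[
\int_{E_j}e^{\ip{g}{b_j}-|b_j|^2/2}\,d\mu_y\leq1.
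\]
By Jensen's inequality $D_j\geq0$, which is the first claim of the lemma. Moreover, the negative part of $\delta_j$ has conditional mean at most $1$, so $|\delta_j|$ has conditional mean at most $D_j+2$. Since $\ip{g}{b_j}-2\ell_j=-\delta_j-D_j$, we get
\[
\Ex\bigl[\,|\ip{g}{b_j}-2\ell_j|\;\big|\;y,E_j\bigr]\leq2D_j+2.
\]
The same bound holds for $\ip{b_k}{b_j}-2\ell_j$, which is the conditional mean of $\ip{g}{b_j}-2\ell_j$ given $y$ and $E_k$. Markov's inequality, conditional on $y$ and $E_j$, now gives \eqref{eq:R2} and \eqref{eq:R3} outside a further event of probability $o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nested}]
Fix $\eta\in(0,1)$, and take $M$ and $\tau$ from Lemma~\ref{lem:typical}. We construct a vector field on each cell of $\mathcal P_L$, for each fixed $y$.

\emph{Cut-off functions.} Call a cell of level $m\geq1$ \emph{regular} if \eqref{eq:R1} and \eqref{eq:R2} hold for it and its ancestors, that is, for $1\leq j\leq k\leq m$. A regular cell has $|b|\leq\sqrt{2M\tau}$. Consider all triples $(A,E,F)$ in which $E$ and $F$ are regular cells, of any levels, and $A$ is a common ancestor of smaller level, possibly $0$. For such a triple, put $c=b_E+b_F-b_A$ and $\Lambda=\ell_E+\ell_F-\ell_A$. Let $\zeta(g)$ be the maximum of $0$ and all values
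\[
\ip gc-|c|^2/2-\Lambda .
\]
Since $e^{\ip gc-|c|^2/2}$ has $\mu_y$-mean $1$, one such value exceeds $\eta\tau$ with $\mu_y$-probability at most $e^{-\eta\tau}p_Ep_F/p_A$. For each choice of the three levels, the sum of $p_Ep_F/p_A$ is at most $\mu_y(\Omega)$. Integrating over $y$, we find
\begin{equation}\label{eq:zeta}
\Pr[\zeta(g)>\eta\tau]\leq L^3e^{-\eta\tau}=o(1).
\end{equation}

For a regular cell $E_m$ with ancestors $E_1,\dots,E_{m-1}$, let $\psi(g)$ be the maximum of $\zeta(g)$ and the numbers $|\ip{g}{b_k}-2\ell_k|$ for $k\leq m$. Define $\chi_m(g)$ as $2-\psi(g)/(\eta\tau)$, truncated to $[0,1]$. For an irregular cell, let $\chi_m=0$. Along a chain of cells, $\chi_m$ is non-increasing in $m$, and it depends only on the cells up to level $m$. Its Lipschitz constant is at most $3\sqrt{2M\tau}/(\eta\tau)$.

\emph{The fields.} Along a chain $E_0\supseteq E_1\supseteq\dots\supseteq E_L$, the numbers $\ell_m$ are non-decreasing. Let $f_m$ be the average of $f$ over $[\ell_{m-1}/\tau,\ell_m/\tau]$, or its value there if this interval is a point. Put $a_m=\chi_mf_m$ and $a_{L+1}=0$, so that $1\geq a_1\geq\dots\geq a_{L+1}=0$. On $E_L$ we use the field
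\[
V(g)=\sum_{m=1}^La_m(g)\,(b_m-b_{m-1}).
\]
Its divergence with respect to $g$ is $O(M/\eta)$ in absolute value. Wherever $a_m>0$, we have $\ip{g}{b_m-b_{m-1}}\geq2(\ell_m-\ell_{m-1})-4\eta\tau$. So $\ip gV\geq-4L\eta\tau$ everywhere. By Lemma~\ref{lem:typical} and \eqref{eq:zeta}, with probability at least $1-\eta-o(1)$ all $\chi_m$ equal $1$ and $\ell_L/\tau\geq(1-\eta)J_L$. In that case $\ip gV\geq2\tau\int_0^{\ell_L/\tau}f-4L\eta\tau$. Since $\tau\to\infty$, it follows that
\begin{equation}\label{eq:flux}
\int\sum_{E\in\mathcal P_L}\int_E\bigl(\ip gV-\operatorname{div}V\bigr)\,d\mu_y\,\frac{dy}{\vol(\Omega)}\;\geq\;2\tau\Bigl(\int_0^\infty f-O(\eta)-o(1)\Bigr).
\end{equation}
The integrand is bounded below by a measurable function of $(x,y)$ with this integral, and only that function is needed in what follows.

\emph{Jumps across walls.} Consider two cells of $\mathcal P_L$ whose last common ancestor $A$ has level $u\in\{0,\dots,L-1\}$. Evaluate their fields $V$ and $V'$ at the same point $g$. The terms with $m\leq u$ agree, so $V-V'=U-U'$, where
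\[
U=\sum_{m>u}a_m(b_m-b_{m-1})=\sum_{m>u}(a_m-a_{m+1})(b_m-b_u),
\]
and $U'$ is defined likewise. The coefficients in the last sum are non-negative and add up to at most $1$. They vanish unless $\chi_m(g)>0$. For such indices $m$ and $n$, \eqref{eq:R2} gives
\[
\ip{b_m-b_u}{b_n-b_u}\leq2(\ell_{\min(m,n)}-\ell_u)+4\eta\tau .
\]
If $U\neq0$, then $\ell_u\geq(1-\eta)\tau J_u$. Hence, by the Cauchy--Schwarz inequality for the averages $f_m$,
\begin{equation}\label{eq:norm}
|U|^2\leq2\sum_{m>u}a_m^2(\ell_m-\ell_{m-1})+4\eta\tau\leq2\tau\int_{(1-\eta)J_u}^\infty f^2+4\eta\tau\leq2\tau\bigl(q_u^2+O(\eta)\bigr).
\end{equation}

Next, let $E$ and $F$ be cells below $A$, one on each chain, whose cut-off functions are positive at $g$. Then $\zeta(g)<2\eta\tau$, and the triple $(A,E,F)$ has $\ip gc\geq2\Lambda-6\eta\tau$. By the definition of $\zeta$, this forces $|c|^2\geq2\Lambda-16\eta\tau$. On the other hand,
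\[
|c|^2=|b_E|^2+|b_F|^2-|b_A|^2+2\ip{b_E-b_A}{b_F-b_A}\leq2\Lambda+\eta\tau+2\ip{b_E-b_A}{b_F-b_A}.
\]
Thus $\ip{b_E-b_A}{b_F-b_A}\geq-9\eta\tau$, and consequently $\ip U{U'}\geq-9\eta\tau$. Together with \eqref{eq:norm}, this yields
\begin{equation}\label{eq:jump}
|V-V'|\leq2\sqrt\tau\,\bigl(q_u+O(\sqrt\eta)\bigr).
\end{equation}
With $u=0$, inequality \eqref{eq:norm} also shows that $|V|=O(\sqrt\tau)$ everywhere.

\emph{The divergence theorem.} The cells of $\mathcal P_L$ and the complement of $\Omega$ form a finite partition into sets of finite perimeter. Almost every point of their reduced boundaries belongs to exactly two of these boundaries, with opposite normals~\cite[Section 4.4]{AFP}. The interfaces between cells whose last common ancestor has level $u$ have total area $\frac12(S_{u+1}-S_u)\vol(\Omega)$. The outer boundary has area $S_0\vol(\Omega)$.

For fixed $y$, the Gauss--Green formula bounds $\sum_E\int_E(\ip gV-\operatorname{div}V)\,d\mu_y$ by the integral of $|V-V'|$ over the interfaces plus the integral of $|V|$ over the outer boundary. In the coordinate $x$, the area element carries the weight $\sqrt t$ times the density of $\mu_y$. We insert \eqref{eq:jump} and integrate over $y$, which turns this weight into $\sqrt t$. So the right-hand side of \eqref{eq:flux} is at most
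\[
\sqrt{t\tau}\,\Bigl(\sum_{u=0}^{L-1}(S_{u+1}-S_u)\,q_u+O(\sqrt\eta)\,S_L+O(S_0)\Bigr).
\]
Now $\sqrt{t\tau}=2\tau/\sqrt{2d}$, $S_L=O(\sqrt d)$, $S_0\leq1$ and $q_L=0$. Summation by parts gives
\[
\sum_{m=1}^L(q_{m-1}-q_m)\,S_m\geq\sqrt{2d}\,\Bigl(\int_0^\infty f-O(\sqrt\eta)-o(1)\Bigr).
\]
Since $\eta$ was arbitrary, the lemma follows.
\end{proof}

\end{document}
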